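\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bD}{\mathbf D}
\newcommand{\bn}{\mathbf n}
\newcommand{\CF}{\mathcal{CF}^{\rm sa}}
\newcommand{\gt}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\SF}{SF}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Singular Fibres, Spectral Flow and the Index of Families}
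\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 58J20, 58J30; Secondary: 19K56, 53C27, 58J50}

\begin{abstract}
We extend the Atiyah--Singer index theorem for families of Dirac operators from fibre bundles to smooth maps with critical points. The maps allowed include all Morse functions in dimension at least three and generic maps $X^{n+k}\to B^k$ with $k\le\min\{n+3,\,n(n-1)/2\}$. The metrics are arbitrary. Each singular fibre carries a distinguished self-adjoint Dirac operator. We show that the operators on all fibres form a continuous family in the gap topology, although the fibres change their topology, and that its index is the Gysin image of the twisting bundle. Moreover, the Atiyah--Patodi--Singer index of a cobordism of even dimension at least four is the spectral flow along the level sets of a Morse function. As an application, we prove a sharp waist inequality for the lowest Dirac eigenvalue.
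\end{abstract}

\maketitle

\section*{Introduction}

This paper extends the index theorem for families, and the equality of index and spectral flow, to families of manifolds which become singular and change their topology.

The notion of continuity which makes this possible is the one studied by Booss-Bavnbek, Lesch and Phillips \cite{BLP}. They gave the space $\CF$ of unbounded self-adjoint Fredholm operators the gap topology, in which $T_j\to T$ means that $(T_j+i)^{-1}\to(T+i)^{-1}$ in norm, and they constructed a homotopy invariant spectral flow $\SF$ for all paths in it. Their question whether $\CF$ classifies $K^1$ was answered affirmatively by Joachim \cite{Jo}; see also \cite{Pr}. Thus every gap continuous family has an index.

For Dirac operators, two classical theorems compute this index. If $f:X\to B$ is a bundle of closed spin manifolds and $E$ is a vector bundle over $X$, the index of the twisted Dirac operators on the fibres is the Gysin image $f_![E]$ \cite{AS}. If $X$ is a cylinder, the spectral flow of the operators on its slices is the index of the operator on $X$ \cite{APS}. The Gysin image and the index on $X$ make sense whether or not $f$ has critical points. It is therefore natural to ask whether they can still be read off from the fibres.

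Cibotaru and Nicolaescu \cite{CN}, following a question of Mrowka, examined this for a Morse function on a pair of pants. They found that the operators on the level curves have different gap limits on the two sides of the critical level, and that a Kashiwara--Wall index enters the formula. We show that this jump is exceptional.

Call a proper map $f:X^{n+k}\to B^k$ \emph{admissible} if, at each critical point, $df$ has corank one and the Hessian has two non-zero eigenvalues of the same sign. The Hessian may be degenerate, and the critical set need not be a manifold. Morse functions are admissible if $\dim X\ge3$, and so are generic maps if $k\le\min\{n+3,\,n(n-1)/2\}$. Let $X$ and $B$ be spin, with arbitrary metrics. Let $r=|\Lambda^kdf|$ be the Jacobian of $f$, and let $Y_b$ be the set of regular points in $f^{-1}(b)$. We prove that the twisted Dirac operator $D_b$ of $Y_b$ is self-adjoint with compact resolvent on
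\[
\dom D_b=\{\psi\in L^2\mid D_b\psi\in L^2,\ r^{-1/2}\psi\in L^2\},
\]
and that $b\mapsto D_b$ is gap continuous on all of $B$ (Theorem \ref{t:cont}). For each signature of the Hessian which we exclude, there is a counterexample in every dimension (Proposition \ref{p:sharp}).

Our main result is that, for closed $X$ and $B$,
\[
\ind\{D_b\}_{b\in B}=f_![E]\in KO^{-n}(B)
\]
(Theorem \ref{t:index}). The singular fibres contribute no correction. In the same way, for an admissible function $f:W\to[0,1]$ on an even-dimensional cobordism with invertible boundary operators,
\[
\ind_{\rm APS}\bD_W^+=\SF\{D_t\}_{t\in[0,1]}
\]
(Theorem \ref{t:sf}). If $W$ is closed, the curve begins and ends at the empty manifold, and all its eigenvalues come from infinity and return there.

Finally, we obtain an analogue for Dirac eigenvalues of the waist inequality for the sphere \cite{Gr}. For every admissible map from the unit sphere $S^{n+k}$ to $\R^k$,
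\[
\inf_{b\ \rm regular}\ \min|\operatorname{spec}D_b|\le\frac n2 ,
\]
which is the value for an equator $S^n$ (Theorem \ref{t:waist}).

All of this rests on a Hardy inequality which is uniform up to the critical set. Near a critical point the fibres are almost invariant under a reflection, and every point is close to the mirror on the scale of the curvature. We turn this into an estimate by a quantitative form of the argument for the invertible double \cite[Chapter 9]{BW}; compare also \cite{ADH2}. The same estimate controls a deformation from $X$ to its fibres, which gives both index theorems.

Let us mention other related work. B\"ar and Dahl \cite{BD} and Ammann, Dahl and Humbert \cite{ADH} control the Dirac spectrum and the kernel, respectively, under a surgery with specially constructed metrics. Kaad and van Suijlekom \cite{KvS} factorize Dirac operators along singular fibrations by working on a dense open set on which the map is a submersion. Connes and Skandalis \cite{CS} represent $f_!$ for every K-oriented map by operators on all of $X$, and our deformation starts from an operator of their kind. Ebert \cite{Eb} proves an index theorem for families of smooth non-compact manifolds. None of these works constructs a continuous family on the singular fibres themselves.

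\subsection{Notations}
Clifford multiplication $c(v)$ is skew-adjoint, with $c(v)^2=-|v|^2$. For a spin manifold $M$ of dimension $m$ we use the graded bundle $\fS_M=P_{\rm Spin}(M)\times_{{\rm Spin}(m)}\Cl_m$ with its right $\Cl_m$-action \cite{LM}. The complex spinor bundle is a direct summand of its complexification, so all estimates hold for complex spinors too. Twisting bundles carry a metric and a metric connection. Real operators are complexified when we take resolvents. The letter $C$ denotes constants which may change from line to line.

\section{Dirac operators on varying manifolds}

\subsection{The gap topology}
Let $S$ be a manifold, possibly with boundary. Let $\pi:\cM\to S$ be a smooth map which near each point of $\cM$ is a projection $\R^m\times S'\to S'$, with $S'$ open in $S$. The fibres $M_s$ may be non-compact or empty. Suppose that we are given a metric and a spin structure on the vertical tangent bundle, a twisting bundle, and a smooth symmetric endomorphism of the twisted spinor bundle. Let $Q_s$ be the sum of the Dirac operator of $M_s$ and this endomorphism.

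Cover $\cM$ by countably many product charts, and trivialize the bundle isometrically over each. Choose smooth functions $\chi_\alpha$ with compact, locally finite supports in these charts and $\sum\chi_\alpha^2=1$. If $\mu_\alpha$ is the volume density of the fibres in the chart $\alpha$, then
\[
J_s:L^2(M_s)\to H:=\bigoplus_\alpha L^2(\R^m;\C^N),\qquad J_s\psi=(\chi_\alpha\mu_\alpha^{1/2}\psi)_\alpha,
\]
is an isometric embedding. The projections $J_sJ_s^*$ are strongly continuous in $s$, as one checks on continuous functions with compact support in one summand.

\begin{dfn}\label{d:gap}
Self-adjoint realizations of the $Q_s$ with compact resolvents form a \emph{gap continuous family} if $s\mapsto J_s(Q_s+i)^{-1}J_s^*$ is norm continuous.
\end{dfn}

\begin{remark}\label{r:gap}
(a) For a second choice $J_s'$, the operators $J_s'J_s^*$ and their adjoints are strongly continuous. Multiplication by such operators preserves norm continuity of compact operators. So the definition does not depend on the choices.

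(b) The spaces $L^2(M_s)$ form a separable continuous field of Hilbert spaces. It becomes trivial after adding a fixed infinite-dimensional space \cite{DD}. On that space choose an invertible self-adjoint operator $T_0$ with compact resolvent. By \cite[Theorem 1.1]{BLP}, Definition \ref{d:gap} then says that $s\mapsto Q_s\oplus T_0$ is a continuous map into $\CF$. For an interval $S$ we thus have the spectral flow of \cite[Section 2]{BLP}. It counts the eigenvalues of $Q_s$ which cross zero upwards, minus those which cross downwards. It is invariant under homotopies with invertible endpoints.

(c) Let $S$ be compact and the $Q_s$ odd and $\Cl_n$-linear. Use trivializations given by spin frames. Then $u\mapsto J_su(Q_s)J_s^*$ is a graded homomorphism from $C_0(\R)$ to the norm continuous families of compact $\Cl_n$-linear operators. It defines $\ind\{Q_s\}\in KO^{-n}(S)$, or in $K^{-n}(S)$ for complex twisting bundles; see \cite{Tr,Jo,Eb}. This index is additive and homotopy invariant, and it vanishes if all $Q_s$ are invertible. For bundles of closed manifolds it is the usual one.
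\end{remark}

\subsection{A criterion for continuity}
The next result produces the self-adjoint realizations and their continuity at the same time.

\begin{prop}\label{p:crit}
Let $w:\cM\to[1,\infty)$ be continuous, and locally Lipschitz on each fibre. Assume:
\begin{enumerate}
\item The sets $\{w\le T\}\cap\pi^{-1}(S')$ are compact for $T<\infty$ and compact $S'\subset S$.
\item On each fibre, $|dw|\le C_sw^2$ for some constant $C_s$.
\item For $s$ in a dense subset $S_0\subset S$, the manifold $M_s$ is complete and
\begin{equation}\label{e:weight}
\int_{M_s}w|\psi|^2\le C\bigl(\|Q_s\psi\|^2+\|\psi\|^2\bigr),\qquad\psi\in C_c^\infty,
\end{equation}
where $C$ can be chosen uniformly near each point of $S$.
\end{enumerate}
Then, for all $s\in S$, the operator $Q_s$ is self-adjoint with compact resolvent on
\[
\dom Q_s=\{\psi\mid w^{1/2}\psi\in L^2,\ Q_s\psi\in L^2\},
\]
where $Q_s\psi$ is taken in the sense of distributions. The family is gap continuous.
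\end{prop}

\begin{proof}
For $s_j\to s$, say that $\psi_j\in L^2(M_{s_j})$ converges weakly or strongly to $\psi\in L^2(M_s)$ if $J_{s_j}\psi_j$ converges in that sense to $J_s\psi$. If $h_j\to h$ weakly or strongly in $H$, then $J_{s_j}^*h_j\to J_s^*h$ in the same sense.

\emph{Step 1: compactness.} Suppose that $\varphi_j\to\varphi$ weakly and that
\begin{equation}\label{e:seq}
(Q_{s_j}+i)\psi_j=\varphi_j,\qquad \int w|\psi_j|^2\le C\|\varphi_j\|^2 .
\end{equation}
Interior elliptic estimates bound $\psi_j$ in $H^1_{\rm loc}$ in each chart. By Rellich's theorem, a subsequence converges in $L^2_{\rm loc}$ in all charts to a solution $\psi$ of $(Q_s+i)\psi=\varphi$. Fatou's lemma gives $\int w|\psi|^2\le C\limsup\|\varphi_j\|^2$, so $\psi\in\dom Q_s$. By (1), all but finitely many $\chi_\alpha$ vanish on $\{w\le T\}$ over a neighbourhood of $s$. The corresponding components of $J_{s_j}\psi_j$ have total squared norm $O(1/T)$. Hence the subsequence converges strongly.

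\emph{Step 2: symmetry.} Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By (1), $\chi_T=\chi(w/T)$ has compact support in $M_s$. By (2), $|d\chi_T|\le Cw\,1_{\{w\ge T\}}$. For $\psi,\varphi\in\dom Q_s$ we obtain
\[
|\langle Q_s\psi,\chi_T\varphi\rangle-\langle\chi_T\psi,Q_s\varphi\rangle|\le C\int_{\{w\ge T\}}w|\psi||\varphi|\longrightarrow0\qquad(T\to\infty).
\]
So $Q_s$ is symmetric, and $Q_s\pm i$ is injective.

\emph{Step 3: self-adjointness.} For $s\in S_0$, completeness implies that $Q_s$ is essentially self-adjoint on $C_c^\infty$. Estimate \eqref{e:weight} passes to the closure. For general $s$ and $\varphi\in L^2(M_s)$, choose $s_j\to s$ in $S_0$ and put $\varphi_j=J_{s_j}^*J_s\varphi$. We can then solve \eqref{e:seq}. Step 1 gives $\psi\in\dom Q_s$ with $(Q_s+i)\psi=\varphi$ and $\int w|\psi|^2\le C\|\varphi\|^2$. The same argument applies to $Q_s-i$. Hence $Q_s$ is self-adjoint, and the estimate in \eqref{e:seq} holds for all parameters, locally uniformly.

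\emph{Step 4: continuity.} Put $R_s=J_s(Q_s+i)^{-1}J_s^*$. Let $s_j\to s$ be arbitrary, and let $h_j\to h$ weakly. Step 1 and the uniqueness of the limit show that $R_{s_j}h_j\to R_sh$ strongly. Taking $s_j=s$, we see that $R_s$ is compact. If $\|R_{s_j}-R_s\|$ did not tend to zero, a subsequence would have weakly convergent unit vectors $h_j$ with $\|(R_{s_j}-R_s)h_j\|$ bounded below. But $R_{s_j}h_j$ and $R_sh_j$ have the same strong limit.
\end{proof}

\section{The Dirac operators on the fibres of a smooth map}

\subsection{Admissible maps}
Let $(X,g)$ and $(B,g_B)$ be Riemannian spin manifolds without boundary, of dimensions $n+k$ and $k$, where $n,k\ge1$. Let $f:X\to B$ be smooth, and let $E$ be a twisting bundle over $X$. At a point where $df$ has corank one, the Hessian of $f$ is a quadratic form on the $(n+1)$-dimensional space $\ker df$, with values in the line $\operatorname{coker}df$.

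\begin{dfn}
The map $f$ is \emph{admissible} if it is proper and if, at every critical point, $df$ has corank one and the Hessian is definite on some two-dimensional subspace.
\end{dfn}

\begin{prop}
(a) A proper map of corank at most one is admissible if its Hessians have rank at least three. This includes proper Morse functions and fold maps with $n\ge2$.

(b) If $X$ is closed and $k\le\min\{n+3,\,n(n-1)/2\}$, the admissible maps are open and dense in $C^\infty(X,B)$.
\end{prop}

\begin{proof}
Among three non-zero real numbers, two have the same sign. This proves (a). Admissibility is an open condition on $2$-jets. The jets of corank at least two have codimension $2(n+2)$. The jets of corank one whose Hessian has rank at most two have codimension $n+1+n(n-1)/2$. In the range of (b), both numbers exceed $\dim X$. So (b) follows from (a) and Thom's transversality theorem.
\end{proof}

We put
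\[
r=|\Lambda^kdf|,\qquad X^\circ=\{r>0\},\qquad Y_b=f^{-1}(b)\cap X^\circ .
\]
The function $r$ is locally Lipschitz on $X$. The splitting $TX^\circ=\ker df\oplus f^*TB$ gives $\ker df$ a spin structure. We write $D_b$ for the Dirac operator of the induced metric on $Y_b$, twisted by $E$.

\subsection{A Hardy inequality on hypersurfaces with a mirror}
Write the points of $\R^{m+1}=\R^2\times\R^{m-1}$ as $(\xi,\eta)$. Fix $a_1,a_2>0$ and constants $C_2,C_3,\dots$. For a smooth function $K(\eta)$ with $|\nabla^jK|\le C_j$ for all $j\ge2$, put
\begin{equation}\label{e:model}
\begin{gathered}
q(\xi)=a_1\xi_1^2+a_2\xi_2^2,\qquad\varrho=\bigl(q(\xi)+|\nabla K(\eta)|^2\bigr)^{1/2},\\
\Gamma=\{q(\xi)+K(\eta)=0,\ \varrho>0\}.
\end{gathered}
\end{equation}
The constants in this subsection depend only on $m$, the $a_i$ and the $C_j$. The function $q+K$ has bounded Hessian, and the length of its gradient is comparable to $\varrho$. Thus $\Gamma$ is a smooth hypersurface with a unit normal $\bn$, and
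\begin{equation}\label{e:curv}
|\mathrm{II}|\le C/\varrho,\qquad|d\varrho|\le C,
\end{equation}
where $\mathrm{II}$ is the second fundamental form.

There are two symmetries. The reflection $\sigma:\xi_1\mapsto-\xi_1$ is an isometry of $\Gamma$ which preserves $\varrho$. Its \emph{mirror} $N=\Gamma\cap\{\xi_1=0\}$ is a smooth hypersurface in $\Gamma$ with unit normal $e_1$. Secondly, the circle $SO(q)$ acts on $\xi$. It need not act by isometries, but it preserves $\Gamma$ and $\varrho$, and \emph{each of its orbits meets $N$}.

We give $\Gamma$ the spin structure induced from $\R^{m+1}$. Two copies of $\fS_\Gamma$ are then isomorphic to the trivial bundle $\Gamma\times\Cl_{m+1}$, with
\[
c(\tau)=\tau\bn,\qquad\nabla_\tau=\partial_\tau+\tfrac12(\partial_\tau\bn)\bn
\]
acting by left multiplication. It suffices to prove our estimates for the Dirac operator $D$ of this bundle.

\begin{lemma}\label{l:mirror}
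For $\psi\in C_c^\infty(\Gamma)$,
\[
\int_N|\psi|^2\le\|\varrho^{1/2}D\psi\|\,\|\varrho^{-1/2}\psi\| .
\]
\end{lemma}

\begin{proof}
We have $e_1^{-1}ve_1=-\sigma v$ for $v\in\R^{m+1}$, and $\bn\circ\sigma=\sigma\bn$. So the map $\psi\mapsto e_1(\psi\circ\sigma)$ is compatible with $c$ and $\nabla$, and it commutes with $D$. Left multiplication by $\bn$ is parallel and anticommutes with $c$, hence with $D$. Therefore
\[
(P\psi)(p)=e_1\bn(\sigma p)\psi(\sigma p)
\]
satisfies $DP=-PD$ and $|P\psi|=|\psi|\circ\sigma$. On $N$ we have $P\psi=c(e_1)\psi$. Green's formula on $\Gamma^+=\Gamma\cap\{\xi_1\ge0\}$ gives
\[
\int_N|\psi|^2=\Bigl|\int_{\Gamma^+}\langle D\psi,P\psi\rangle+\langle\psi,PD\psi\rangle\Bigr|\le\int_\Gamma|D\psi|\,\bigl(|\psi|\circ\sigma\bigr).
\]
Now use the Cauchy--Schwarz inequality and $\varrho\circ\sigma=\varrho$.
\end{proof}

Next we recover $\psi$ from $D\psi$ and $\psi|_N$. Put $\Theta(\xi,\eta)=(q(\xi)^{1/2},\eta)\in\R^m$. Then $\varrho$ is a Lipschitz function of $\Theta$, with constant $L=\max\{1,C_2\}$. For $p\in\Gamma$ and $l=1,2$ define the tube
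\[
T_l(p)=\Bigl\{p'\in\Gamma\Bigm||\Theta(p')-\Theta(p)|<\frac{l\,\varrho(p)}{4L}\Bigr\}.
\]
On $T_2(p)$ we have $|\varrho-\varrho(p)|\le\varrho(p)/2$, so the tube is relatively compact in $\Gamma$. It is invariant under the circle. Hence \emph{every connected component of $T_2(p)$ meets $N$}.

\begin{lemma}\label{l:obs}
For each $\delta>0$ there is $C_\delta$ such that, for all $K$, all $p\in\Gamma$ with $\varrho(p)\le1$ and all smooth $\psi$,
\[
\int_{T_1(p)}\frac{|\psi|^2}{\varrho}\le\delta\int_{T_2(p)}\frac{|\psi|^2}{\varrho}
+C_\delta\Bigl(\int_{T_2(p)}\varrho|D\psi|^2+\int_{N\cap T_2(p)}|\psi|^2\Bigr).
\]
\end{lemma}

\begin{proof}
Let $p=(\xi_0,\eta_0)$ and $\varrho_0=\varrho(p)$. Substitute $(\varrho_0\xi,\eta_0+\varrho_0\eta)$ for $(\xi,\eta)$. This replaces $K$ by $\varrho_0^{-2}K(\eta_0+\varrho_0\eta)$, which obeys the same bounds since $\varrho_0\le1$. It divides $\varrho$ by $\varrho_0$, and it multiplies the four integrals by one and the same factor. So we may assume that $\varrho(p)=1$ and $\eta_0=0$. Then $q(\xi_0)$, $|K(0)|$ and $|\nabla K(0)|$ are at most $1$.

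Suppose that the assertion fails for some $\delta$. Then there are such normalized data $K_j,p_j$ and spinors $\psi_j$ for which the left side equals $1$, the first integral on the right is at most $1/\delta$, and the last two integrals tend to zero. After passing to a subsequence, $p_j\to p$ and $K_j\to K$ in $C^\infty_{\rm loc}$. Since $\varrho\ge1/2$ on the tubes, the hypersurfaces converge smoothly near every point of the limit tube $T_2(p)$.

By interior elliptic estimates, a further subsequence of $\psi_j$ converges to some $\psi$ on $T_2(p)$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The closure of $T_1(p)$ is compact in $T_2(p)$, so $\psi\ne0$. Moreover $D\psi=0$, and $\psi|_N=0$ by the trace theorem.

By Green's formula, $\psi1_{\{\xi_1>0\}}$ and $\psi1_{\{\xi_1<0\}}$ are weak solutions of the Dirac equation, and so they are smooth solutions. Every component of $T_2(p)$ meets $N$, so each of the two vanishes on an open subset of every component. The unique continuation property of Dirac operators \cite[Chapter 8]{BW} gives $\psi=0$, a contradiction.
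\end{proof}

\begin{prop}\label{p:hardy0}
If $\psi\in C_c^\infty(\Gamma)$ is supported in $\{\varrho\le1\}$, then
\[
\int_\Gamma\varrho^{-1}|\psi|^2+\int_\Gamma\varrho|\nabla\psi|^2\le C\int_\Gamma\varrho|D\psi|^2 .
\]
\end{prop}

\begin{proof}
Choose a maximal set of points $p_i\in\operatorname{supp}\psi$ for which the balls in $\R^m$ with centres $\Theta(p_i)$ and radii $\varrho(p_i)/(12L)$ are disjoint. By maximality and the Lipschitz property of $\varrho$, the tubes $T_1(p_i)$ cover $\operatorname{supp}\psi$. Tubes $T_2(p_i)$ with a common point have comparable radii. Comparing volumes in $\R^m$, we see that at most $C_0$ of them contain a given point, where $C_0$ depends only on $m$.

Put $I=\int\varrho^{-1}|\psi|^2$ and $I'=\int\varrho|D\psi|^2$. Sum Lemma \ref{l:obs} over $i$ with $\delta=1/(2C_0)$, and apply Lemma \ref{l:mirror}:
\[
I\le\tfrac12I+C\bigl(I'+(II')^{1/2}\bigr).
\]
Hence $I\le CI'$. Finally, apply the Lichnerowicz formula to $\varrho^{1/2}\psi$. By \eqref{e:curv} we have $|\scal|\le C\varrho^{-2}$ and $|d\varrho^{1/2}|\le C\varrho^{-1/2}$. This gives $\int\varrho|\nabla\psi|^2\le C(I+I')$.
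\end{proof}

\subsection{Continuity across the critical values}
We transfer the inequality to the fibres of $f$. For later use we treat at the same time the metrics
\[
g_\eps=g+\eps^{-2}f^*g_B,\qquad0<\eps\le1,
\]
on $X$.

\begin{prop}\label{p:hardy}
Let $f$ be admissible and $Z\subset X$ compact. Let $M$ be either $(X,g_\eps)$ or a fibre $Y_b$ over a regular value; in the second case put $\eps=0$. Then the twisted Dirac operator $D_M$ satisfies
\begin{equation}\label{e:hardy}
\int_M(r^2+\eps^2)^{-1/2}|\psi|^2\le C\bigl(\|D_M\psi\|^2+\|\psi\|^2\bigr)
\end{equation}
for all smooth $\psi$ supported in $Z\cap M$. The constant does not depend on $b$ or $\eps$. It is also uniform over compact smooth families of twisting bundles.
\end{prop}

\begin{proof}
The estimate is trivial where $r$ or $\eps$ is bounded below. Since $g_\eps\ge g$, a fixed partition of unity on $X$ has uniformly bounded differentials on $M$. So it suffices to prove \eqref{e:hardy} for small $\eps$ and for $\psi$ supported in a small fixed neighbourhood of a critical point $x_0$.

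\emph{Normal form.} Choose coordinates $(u,t)\in\R^{k-1}\times\R$ centred at $f(x_0)$ and orthonormal there, such that the image of $df_{x_0}$ is $\{t=0\}$. There are coordinates $(u,v)\in\R^{k-1}\times\R^{n+1}$ centred at $x_0$ in which $f(u,v)=(u,F(u,v))$ and $dF(0)=0$. After a linear change of $v$, the vectors $\partial/\partial v_j$ are orthonormal at $x_0$ and the Hessian $\partial_v^2F(0)$ is diagonal. Changing the sign of $t$ if necessary, we may assume that its first two entries $2a_1,2a_2$ are positive. The Morse lemma with parameters, applied to $(v_1,v_2)$, gives new coordinates with
\[
F=a_1v_1^2+a_2v_2^2+G(u,v'),\qquad v'=(v_3,\dots,v_{n+1}).
\]
As the Hessian is diagonal, this change of coordinates can be chosen so that its differential is the identity on $\ker df_{x_0}$. Thus the $\partial/\partial v_j$ are still orthonormal at $x_0$. Near $x_0$ the function $r$ is comparable to $|\partial_vF|$. Extend $G$ from a neighbourhood of $0$ to a smooth function with compact support, and let $U_\delta=\{|u|,|v|<\delta\}$.

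\emph{Identification with the model.} Put $\xi=(v_1,v_2)$. If $M$ is the fibre over $(u_0,t_0)$, then $M\cap U_\delta$ is an open subset of the hypersurface \eqref{e:model} with
\[
\eta=v',\qquad K=G(u_0,v')-t_0 .
\]
If $M=(X,g_\eps)$, embed $U_\delta$ by $(u,v)\mapsto(v,y,z)=(v,u/\eps,F/\eps)$. The image is an open subset of the hypersurface \eqref{e:model} with
\[
\eta=(v',y,z),\qquad K=G(\eps y,v')-\eps z .
\]
In both cases the bounds $C_j$ are uniform, and $\varrho$ is comparable to $(r^2+\eps^2)^{1/2}$. In particular $\varrho\le C(\delta+\eps)$. Since $U_\delta$ is contractible, the spin structure of $M\cap U_\delta$ is the one induced from the ambient Euclidean space.

\emph{Comparison of the metrics.} The metric of $M$ is the restriction of an ambient metric $\hat g$. For a fibre, $\hat g$ is the restriction of $g$ to $\{u=u_0\}$. In the second case, $\hat g$ is the sum of two terms: the metric $g$ with $u=\eps y$ substituted, and the form in $dy,dz$ whose coefficients are those of $g_B$ at $(\eps y,\eps z)$. In both cases $\hat g$ differs from the Euclidean metric by $O(\delta+\eps)$ along $M\cap U_\delta$, and its first derivatives are bounded. Let $h$ be the difference of the metrics of $M$ and $\Gamma$. By \eqref{e:curv} and $\varrho\le C(\delta+\eps)$,
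\[
|h|\le C(\delta+\eps),\qquad|\nabla h|\le C+C(\delta+\eps)/\varrho\le C(\delta+\eps)/\varrho .
\]

Identify the spinor bundles of the two metrics as in \cite{BG}. The formula given there shows that the two Dirac operators, applied to $\psi$, differ by at most $C(|h||\nabla\psi|+|\nabla h||\psi|)$. In a fixed trivialization over $U_\delta$, the connection form of the twisting bundle is bounded on $M$, again because $g_\eps\ge g$. Altogether,
\[
|D_M\psi-D\psi|\le C(\delta+\eps)\bigl(|\nabla\psi|+\varrho^{-1}|\psi|\bigr).
\]
For small $\delta$ and $\eps$, Proposition \ref{p:hardy0} absorbs this error. We obtain
$\int\varrho^{-1}|\psi|^2\le C\int\varrho|D_M\psi|^2$, which implies \eqref{e:hardy}.
\end{proof}

\begin{theorem}\label{t:cont}
Let $f:X\to B$ be admissible.

(a) For every $b\in B$, the operator $D_b$ is self-adjoint with compact resolvent on
\[
\dom D_b=\{\psi\in L^2(Y_b)\mid D_b\psi\in L^2,\ r^{-1/2}\psi\in L^2\}.
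\]

(b) The family $\{D_b\}_{b\in B}$ is gap continuous.
\end{theorem}

\begin{proof}
Apply Proposition \ref{p:crit} to $f:X^\circ\to B$ with $w=1+1/r$. Condition (1) holds since $f$ is proper, and (2) since $r$ is Lipschitz near each compact fibre $f^{-1}(b)$. The regular values are dense by Sard's theorem, and their fibres are closed manifolds. So (3) is Proposition \ref{p:hardy}.
\end{proof}

At a regular value, $D_b$ is the ordinary Dirac operator of a closed manifold. By continuity, the realization in (a) is the only one which extends these to a gap continuous family. The condition on the Hessian cannot be relaxed to any other signature.

\begin{prop}\label{p:sharp}
Let $n\ge1$ and $p_+,p_-\in\{0,1\}$. There is a function on a closed spin manifold of dimension $n+1$ with the following properties. All critical points on some level have Hessians with $p_+$ positive and $p_-$ negative eigenvalues, and the Dirac operators of the regular levels have no gap continuous extension to this level.
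\end{prop}

\begin{proof}
In a gap continuous family, $\|(D_t+i)^{-1}\|$ is continuous. For $p_++p_-\le1$, take $S^1\times Z$ with $Z$ closed and spin. Take a function on $S^1$ with a unique global minimum or maximum, of the form $\pm x^2$ or $x^4$. The nearby levels are empty on one side, and are two copies of $Z$ on the other. So the norm of the resolvent jumps.

The case $p_+=p_-=1$ is the phenomenon found in \cite{CN}. Take $S^2\times Z$, and a Morse function on $S^2$ with one saddle. Its critical level is a figure eight, with loops of lengths $\ell_1,\ell_2$. The level circles carry the bounding spin structure. Hence the lowest eigenvalue of $D_t^2$ is $\pi^2/\ell(t)^2+\min\operatorname{spec}D_Z^2$, where $\ell(t)$ is the length of the longest circle. The two one-sided limits of $\ell(t)$ are $\ell_1+\ell_2$ and $\max\{\ell_1,\ell_2\}$.
\end{proof}

\section{The index of the family}

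\subsection{A deformation from the total space to the fibres}\label{ss:def}
We connect the family $\{D_b\}$ to a family of operators on $X$. The device is familiar: a potential confines spinors to a neighbourhood of $f^{-1}(b)$, where it forms a harmonic oscillator in the normal directions. The point is that the resulting homotopy is gap continuous also at the singular fibres. We need it in two settings, with $f$ admissible in both.

\smallskip\noindent
\emph{Setting} (A): \emph{$X$ and $B$ are closed, and $8$ divides $k$.} Let $\Sigma=\Sigma^+\oplus\Sigma^-$ be the real spinor bundle of $B$. Let $\hat c$ be Clifford multiplication composed with the grading, so that $\hat c(z)$ is odd and symmetric with square $|z|^2$. Write the points of $B\times B$ near the diagonal as $(\exp_bz,b)$. Define a graded bundle $V$ over $B\times B$ as follows. Put $V^-_{(y,b)}=\Sigma_b^-$ everywhere. Let $V^+_{(y,b)}$ be $\Sigma_b^+$ near the diagonal and $\Sigma_b^-$ off the diagonal, glued by $\hat c(z)/|z|$. By the difference construction,
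\begin{equation}\label{e:thom}
[V^+]-[V^-]=\Delta_!(1)\in KO^k(B\times B)\cong KO^0(B\times B),
\end{equation}
where $\Delta$ is the diagonal embedding. Choose an even metric connection on $V$.

Let $h$ be a function which equals $|z|$ near the diagonal and is smooth and positive off the diagonal. Multiplying the identification of $V^+$ and $V^-$ by $h$ gives a smooth odd symmetric endomorphism $\Phi$ of $V$. It satisfies $\Phi^2=h^2$, and $\Phi=\hat c(z)$ near the diagonal. For fixed $b$, pull $V$ back by $x\mapsto(f(x),b)$. We work on the bundle $V\gt\fS_X\otimes E$ over $X$.

\smallskip\noindent
\emph{Setting} (B): \emph{$B=\R$, $\dim X$ is even, and $X$ has cylindrical ends.} On the ends, $g$ and the connection of $E$ are products, and $f$ is the unit speed coordinate. We use twisted complex spinors with their grading $\gamma$, and put $\Phi(y,b)=(b-y)\gamma$ and $h=|y-b|$.

\smallskip
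In both settings $\Phi$ anticommutes with Clifford multiplication. Let $\bD_\eps$ be the twisted Dirac operator of $(X,g_\eps)$, and put
\[
Q_{b,\eps}=\bD_\eps+\eps^{-1}\Phi(f(\cdot),b),\qquad(b,\eps)\in B\times(0,1].
\]
To include $\eps=0$, define $\cM\to B\times[0,1]$ by
\[
M_{b,\eps}=X\quad(\eps>0),\qquad M_{b,0}=T_bB\times Y_b .
\]
Let $(v,y)$ be coordinates on an open subset of $X^\circ$ with $f(v,y)=y$. We use $(v,z,b,\eps)$ as coordinates on $\cM$ near $\eps=0$. They describe the point $(v,\exp_b\eps z)$ of $X$ if $\eps>0$, and the point $(z,(v,b))$ of $T_bB\times Y_b$ if $\eps=0$. This is an open part of the deformation to the normal cone of the graph of $f$.

In these coordinates $g_\eps$ extends smoothly to $\eps=0$, where it is the product metric on $T_bB\times Y_b$. The spin structure extends to the product spin structure. The twisting bundles extend by pull-back along the smooth map $\cM\to X\times B$. The potential extends smoothly, as $\hat c(z)$ in (A) and as $-z\gamma$ in (B). This defines $Q_{b,0}$.

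\begin{prop}\label{p:def}
(a) The operators $Q_{b,\eps}$, $(b,\eps)\in B\times[0,1]$, have self-adjoint realizations with compact resolvent which form a gap continuous family.

(b) The family $\{Q_{b,0}\}$ is the direct sum of $\{D_b\}$ and a family of invertible operators. In setting (A), the first summand is understood through the periodicity isomorphism between graded $\Cl_{n+k}$-modules and graded $\Cl_n$-modules.
\end{prop}

\begin{proof}
(a) We apply Proposition \ref{p:crit} with $S_0=B\times(0,1]$ and
\[
w=1+(r^2+\eps^2)^{-1/2}+\eps^{-1}h(f(x),b).
\]
For $\eps=0$ this reads $w=1+1/r+|z|$.

Consider a sequence in $\cM$ on which $w$ is bounded and $(b_j,\eps_j)$ converges. If $\lim\eps_j>0$, it has a convergent subsequence because $f$ is proper. If $\eps_j\to0$, then eventually $r$ is bounded below and $z$ is bounded, so again a subsequence converges. This proves (1). For covectors $\alpha$ on $B$ we have
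\begin{equation}\label{e:slow}
|f^*\alpha|_{g_\eps}\le\eps|\alpha| .
\end{equation}
Since $r$ and $h$ are Lipschitz, (2) follows.

By \eqref{e:slow}, the anticommutator of $\bD_\eps$ and $\eps^{-1}\Phi$ is a uniformly bounded endomorphism. Hence
\begin{equation}\label{e:square}
\|\bD_\eps\psi\|^2+\|\eps^{-1}h\psi\|^2\le\|Q_{b,\eps}\psi\|^2+C\|\psi\|^2 .
\end{equation}
Together with \eqref{e:hardy}, this gives (3). In setting (B), estimate \eqref{e:hardy} holds for all compactly supported $\psi$ with one constant, because $r=1$ on the ends.

(b) In setting (A) we have
\begin{equation}\label{e:product}
Q_{b,0}=H_b\gt1+1\gt D_b,\qquad H_b=D_{T_bB}+\hat c(z),
\end{equation}
where $H_b$ acts on $L^2(T_bB;\Sigma_b\gt\fS_{B,b})$. Write $\Cl_k=\Sigma_0\otimes\Sigma_0^*$, where $\Sigma_0$ is the real spinor module. Then $\Sigma_b\gt\fS_{B,b}\cong\Lambda^*T_bB\gt\Sigma_0^*$, and $H_b$ is the harmonic oscillator $d+d^*\pm(z\wedge{}+\iota_z)$ on the first factor. The spectrum of its square is $\{0,2,4,\dots\}$. On forms, its kernel is a line spanned by a Gaussian, and ${\rm Spin}(k)$ acts trivially on this line. The line is even; this is the usual normalization of the Thom class in \eqref{e:thom}, for which $\id_!=\id$. So the kernels of the $H_b$ form the trivial bundle with fibre $\Sigma_0^*$, which is the module that implements periodicity.

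The products of eigenvectors of $H_b^2$ and of $D_b^2$ span a core for the right side of \eqref{e:product}. They lie in $\dom Q_{b,0}$, by Theorem \ref{t:cont} and the Gaussian decay in $z$. Thus \eqref{e:product} is an equality of self-adjoint operators. On $\ker H_b\gt L^2(Y_b)$ it gives $D_b$. On the orthogonal complement, $Q_{b,0}^2=H_b^2+D_b^2\ge2$. This splitting depends continuously on $b$.

In setting (B), let $\nu=\operatorname{grad}f/r$. We identify the spinor bundle of $Y_b$ with the positive spinors of $X$, with Clifford multiplication $c(\nu)^{-1}c(v)$. We identify positive and negative spinors by $c(\nu)$. Then
\[
Q_{b,0}=\begin{pmatrix}-z&-\partial_z\\ \partial_z&z\end{pmatrix}+\begin{pmatrix}0&D_b\\ D_b&0\end{pmatrix}.
\]
The two terms anticommute. The square of the first has spectrum $\{0,2,4,\dots\}$, and its kernel consists of the pairs $e^{-z^2/2}(\psi,\psi)$. On this kernel the second term acts as $D_b$. We conclude as before.
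\end{proof}

\subsection{The index theorem}

\begin{theorem}\label{t:index}
Let $f:X^{n+k}\to B^k$ be an admissible map between closed Riemannian spin manifolds, and let $E$ be a real twisting bundle over $X$. Then
\[
\ind\{D_b\}_{b\in B}=f_![E]\in KO^{-n}(B).
\]
For complex $E$ the same formula holds in $K^{-n}(B)$.
\end{theorem}

\begin{proof}
For a torus $T^j$, the map $f\times\id:X\times T^j\to B\times T^j$ is admissible. Both sides of the formula for this map restrict on $B\times\{\rm pt\}$ to those for $f$. So we may assume that $8$ divides $k$ and use setting (A). By Proposition \ref{p:def} and Remark \ref{r:gap}(c),
\[
\ind\{D_b\}=\ind\{Q_{b,0}\}=\ind\{Q_{b,1}\}.
\]
The last family lives on the trivial bundle $p:X\times B\to B$, whose fibre is closed. We may therefore remove the potential by a linear homotopy. What remains is the family of Dirac operators of $(X,g_1)$ twisted by $E$ and the graded bundle $(f\times\id)^*V$. The index theorem for fibre bundles \cite{AS}, in its Clifford linear form \cite[Section III.16]{LM}, and \eqref{e:thom} give
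\[
\ind\{Q_{b,1}\}=p_!\bigl({\rm pr}_X^*[E]\cdot(f\times\id)^*\Delta_!(1)\bigr).
\]
The map $f\times\id:X\times B\to B\times B$ is transverse to the diagonal, and the preimage of the diagonal is the image of the graph embedding $j=(\id,f)$. Hence $(f\times\id)^*\Delta_!(1)=j_!(1)$. By the projection formula, the right side equals $p_!j_![E]=f_![E]$.
\end{proof}

\subsection{Operator curves on cobordisms}
Let $W$ be a compact Riemannian spin manifold of even dimension, with a Hermitian twisting bundle $E$. Let $f:W\to[0,1]$ satisfy $\partial W=f^{-1}(\{0,1\})$. Either end may be empty. We assume that the metric and the connection are products near $\partial W$, with $f$ as the unit speed normal coordinate. The operators $D_t$ act on complex spinors, with the convention of the preceding subsections. On a product, this convention reads $\bD_W^+=c(\nu)(\partial_t+D_t)$.

\begin{theorem}\label{t:sf}
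Suppose that the Hessian of $f$ is definite on some two-plane at each critical point. This holds, for instance, if $f$ is a Morse function and $\dim W\ge4$. Suppose also that $D_0$ and $D_1$ are invertible. Then the curve $t\mapsto D_t$ is gap continuous, and
\[
\ind_{\rm APS}\bD_W^+=\SF\{D_t\}_{t\in[0,1]} .
\]
\end{theorem}

\begin{proof}
Attach half-infinite cylinders to $W$, and extend $f$ to a proper function on the resulting manifold $X$. We are then in setting (B). Continuity follows from Theorem \ref{t:cont}. Choose $\lambda>0$ such that $D_0^2,D_1^2\ge\lambda^2$.

\emph{Step 1: invertibility at the endpoints.} Consider $P=\bD_\eps+\phi\gamma$, where $\phi$ is a locally Lipschitz function of $f$ with $|d\phi|_{g_\eps}\le1$. On either end, the tangential part of $P$ anticommutes with the rest. So $\|P\psi\|\ge\lambda\|\psi\|$ for $\psi$ supported in the ends, and $P$ is Fredholm. For arbitrary $\psi$ we have
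\begin{equation}\label{e:mass}
\|P\psi\|^2\ge\|\phi\psi\|^2-\|\psi\|^2 .
\end{equation}
Suppose that $|\phi|\ge L/2$ on $\{f\ge-L/2\}$. Choose functions $\chi_1,\chi_2$ of $f$ with $\chi_1^2+\chi_2^2=1$ and $|d\chi_i|\le C/L$, supported in $\{f\le0\}$ and in $\{f\ge-L/2\}$ respectively. Then
\begin{align*}
\|P\psi\|^2&=\sum_i\bigl(\|P\chi_i\psi\|^2-\|\,|d\chi_i|\psi\|^2\bigr)\\
&\ge\bigl(\min\{\lambda^2,L^2/4-1\}-C/L^2\bigr)\|\psi\|^2 .
\end{align*}
The same holds if $|\phi|\ge L/2$ on $\{f\le L/2\}$. Fix $L$ so large that $P$ is invertible in both cases, for all $\eps\in(0,1]$.

\emph{Step 2: from the level sets to $X$.} By Step 1, the operators $Q_{\pm L,\eps}$ are invertible for $\eps>0$. By Proposition \ref{p:def}(b) they are also invertible for $\eps=0$. Since $D_b$ is constant and invertible on each component of $\R\setminus(0,1)$, homotopy invariance gives
\[
\SF\{D_t\}_{t\in[0,1]}=\SF\{Q_{b,0}\}_{|b|\le L}=\SF\{\bD_1+(b-f)\gamma\}_{|b|\le L}.
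\]

\emph{Step 3: removing $f$.} For $2L\le T\le\infty$ put $f_T=\max\{-T,\min\{f,T\}\}$, and let $R_T$ be the resolvent of $\bD_1+(b-f_T)\gamma$ at $-i$. For $|b|\le L$, estimate \eqref{e:mass} gives $\|fR_\infty\|\le C$ and $\|1_{\{|f|>T\}}R_T^*\|\le C/T$. Since $R_T-R_\infty=R_T(f_T-f)\gamma R_\infty$, we get $\|R_T-R_\infty\|\le C/T$. So decreasing $T$ from $\infty$ to $2L$ is a homotopy of paths in $\CF(L^2(X))$. We follow it by the homotopy which replaces $f_{2L}$ by $\tau f_{2L}$, with $\tau$ decreasing from $1$ to $0$. By Step 1, the operators at $b=\pm L$ remain invertible throughout.

We arrive at the path $\bD_1+b\gamma$, whose square is $\bD_1^2+b^2$. Only the eigenvalues $\pm b$ on $\ker\bD_1^\pm$ cross zero. Its spectral flow is therefore the $L^2$-index of $\bD_1^+$ on $X$. As the boundary operators are invertible, this is the index with Atiyah--Patodi--Singer boundary conditions \cite[Part I, Section 3]{APS}. That index is unchanged when $g_1$ is deformed linearly to $g$, since these metrics are products near $\partial W$ and induce the same metric on it.
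\end{proof}

Step 3 is close to the description of the index by a mass term in \cite{FF}.

\section{Small eigenvalues on the fibres}

For a closed Riemannian spin manifold $Y$, let $\lambda(Y)$ be the smallest modulus of an eigenvalue of the untwisted Dirac operator. We put $\lambda(\emptyset)=\infty$. In this section $X$ is closed and spin, and $B$ is a closed spin manifold or $\R^k$. We regard maps to $\R^k$ as maps to $S^k$.

\begin{cor}\label{c:harmonic}
Suppose that the Dirac operator of $X$ twisted by $E$ has non-zero index in $KO^{-n-k}({\rm pt})$, or in $K^{-n-k}({\rm pt})$ if $E$ is complex.

(a) For every metric on $X$ and every admissible $f:X\to B$, some $D_b$ has a non-zero kernel. Moreover, the operators over regular values have eigenvalues arbitrarily close to zero.

(b) If $\dim X$ is divisible by four, then for every metric and every Morse function on $X$, the untwisted operators on complex spinors satisfy
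\[
\sum_{t\in\R}\dim\ker D_t\ge|\hat A(X)| .
\]
\end{cor}

\begin{proof}
The index on $X$ is the Gysin image of $f_![E]$ under $B\to{\rm pt}$. So $f_![E]\ne0$, and by Theorem \ref{t:index} some $D_b$ is not invertible. Then $\|(D_b+i)^{-1}\|=1$. By Theorem \ref{t:cont} and Sard's theorem, this norm is arbitrarily close to $1$ at regular values. This proves (a). For (b), use Theorem \ref{t:sf}. If the sum is finite, each level contributes at most $\dim\ker D_t$ to the modulus of the spectral flow.
\end{proof}

\begin{theorem}\label{t:waist}
Let $X$ be a closed connected Riemannian spin manifold of dimension $m=n+k$. Suppose that there is a smooth $1$-Lipschitz map $u:X\to S^m$ of non-zero degree to the unit sphere. Then every admissible map $f:X\to B^k$ satisfies
\[
\inf_{b\ \rm regular}\lambda(Y_b)\le\frac n2 .
\]
If $n\ge2$, it also satisfies
\[
\inf_{b\ \rm regular}\ \min\scal_{Y_b}\le n(n-1).
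\]
Equality holds in both for the orthogonal projection $S^{n+k}\to\R^k$.
\end{theorem}

\begin{proof}
We first make an observation. Let $Y$ be closed of dimension $n$, and let $d+\omega$ be a metric connection on a trivial bundle over $Y$ with $\|\omega(v)\|\le|v|/2$. Then the twisted Dirac operator differs from $D_Y\otimes1$ by $\sum_ic(e_i)\otimes\omega(e_i)$, which has norm at most $n/2$. So if the twisted operator has an eigenvalue $\mu$, then $\lambda(Y)\le n/2+|\mu|$.

Let $\mathbb S$ be the complex spinor module of $\R^{m+1}$. Suppose first that $m$ is even. Then $A(x)=ic(u(x))$ is a Hermitian involution of $X\times\mathbb S$. Its eigenbundles $E_\pm$ are parallel for the connection $d+\frac12A\,dA$, and $\|A\,dA(v)\|\le|v|$. They are pulled back from the half-spinor bundles of $S^m$, so the twisted Dirac operators on $X$ have indices
\[
\operatorname{rk}(E_\pm)\,\hat A(X)\pm\deg u ,
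\]
up to the labelling of $E_\pm$. At least one of these is not zero. Corollary \ref{c:harmonic}(a) and the observation give the first inequality.

If $m$ is odd, then $U(x)=c(u(x)):\mathbb S^+\to\mathbb S^-$ is unitary. It is the pull-back of a generator of $K^1(S^m)$, and $\|U^{-1}dU(v)\|\le|v|$. On $X\times[0,1]$ consider the connection $d+\beta(\theta)U^{-1}dU$, where $\beta$ increases from $0$ to $1$ and is constant near the ends. Gluing the ends by $U$ gives a bundle with connection over $X\times S^1$, whose twisted Dirac operator has index $\pm\deg u$. Apply Corollary \ref{c:harmonic}(a) to the admissible map $f\times\id$. Its regular fibres are the $Y_b\times\{\theta\}$ with $b$ regular. On such a fibre, the connection differs from one of the trivial connections $d$ and $d+U^{-1}dU$ by a form of norm at most $\min\{\beta,1-\beta\}\le1/2$. So the observation applies again.

The second inequality follows from the first and from Friedrich's estimate $\lambda(Y)^2\ge\frac n{4(n-1)}\min\scal_Y$ \cite{Fr}. Finally, the orthogonal projection is a fold map with definite Hessians, so it is admissible. Its non-empty regular fibres are round spheres of radius $R\le1$, with $\lambda=n/(2R)$ and $\scal=n(n-1)/R^2$.
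\end{proof}

\begin{remark}
(a) When $B$ is a point, the two inequalities are due to B\"ar \cite{Ba} and Llarull \cite{Ll}. The comparison with a trivial connection goes back to Vafa and Witten \cite{VW}. The twisting bundles above are the ones used in \cite{Ba,Ll,LSW}. Theorem \ref{t:index} is what allows us to pass from $X$ to one of its fibres, with the constant belonging to the dimension of the fibre.

(b) Our arguments do not cover critical points of corank two or more, where in general there is no mirror. Such points occur for generic maps when $k\ge n+4$. We do not know whether Theorems \ref{t:cont} and \ref{t:index} hold for all generic maps in that range.
\end{remark}

\end{document}
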